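\documentclass[11pt,letterpaper,reqno]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Density theorems for simplices in the critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every measurable subset of $\R^n$, $n\geq2$, of positive upper Banach density contains isometric copies of all sufficiently large dilates of any given non-degenerate $n$-dimensional simplex. This removes the additional dimension from Bourgain's theorem of 1986 and, in particular, settles the case of triangles in the plane. The same holds for anisotropic power-type dilates, which Kova\v{c} found in subsets of $\R^{n+1}$. For $n\geq3$ the edges meeting at a vertex can even be dilated independently of each other. In the plane they cannot, and we identify the exact obstruction. The main ingredient is an inequality that controls the number of copies of a simplex by local Fourier coefficients. It rests on semiclassical measures and on a rigidity property of unit distances.
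\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview of previous results}
This paper is about finite configurations that occur, at every large scale, in every measurable set $A\subseteq\R^d$ of positive \emph{upper Banach density}
\[ \overline{\delta}(A):=\limsup_{R\to\infty}\sup_{x\in\R^d}\frac{|A\cap(x+[0,R]^d)|}{R^d}. \]
Pairs of points in the plane have this property, by the work of Furstenberg, Katznelson, and Weiss \cite{FKW} and of Falconer and Marstrand \cite{FM}. Bourgain \cite{B} treated the vertex set $\Delta$ of any non-degenerate $n$-dimensional simplex:
\begin{itemize}
\item[] \emph{If $A\subseteq\R^{n+1}$ is measurable and $\overline{\delta}(A)>0$, then $A$ contains an isometric copy of $\lambda\Delta$ for all sufficiently large $\lambda$.}
\end{itemize}
Kova\v{c} \cite[Theorem~1]{K} allowed different edges to grow at different rates. Fix linearly independent unit vectors $u_1,\ldots,u_n\in\R^n$ and numbers $a_1,\ldots,a_n,b_1,\ldots,b_n>0$, and put
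\begin{equation}\label{eq:aniso}
\Delta_\lambda:=\{\mathbf{0},\lambda^{a_1}b_1u_1,\ldots,\lambda^{a_n}b_nu_n\}.
\end{equation}
His result is the following:
\begin{itemize}
\item[] \emph{If $A\subseteq\R^{n+1}$ is measurable and $\overline{\delta}(A)>0$, then $A$ contains an isometric copy of $\Delta_\lambda$ for all sufficiently large $\lambda$.}
\end{itemize}

Both proofs move one vertex along a circle while the others stay fixed, and so do the later proofs of Bourgain's theorem \cite{HLM,LM1,LM2}. In $\R^n$ there is no room for such a motion. Whether the theorem holds in $\R^n$ for $n\geq2$ is recorded as an open question in \cite{K}, and the planar case is stated as a conjecture in \cite{CHIU}. The closest results that we know of weaken the conclusion. All large dilates of a triangle can be found in any $\varepsilon$-neighborhood of a planar set of positive upper density \cite{FKW}, and Ziegler \cite{Z} extended this to all finite configurations. For three collinear points the neighborhood cannot be replaced by the set itself \cite{B,G}. More recent work has concerned flexible configurations \cite{KP}, pairs of sets \cite{P}, and sets of density close to $1$ \cite{KS}.

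\subsection{Statements of new results}
Our first result shows that the additional dimension is not needed.

\begin{theorem}\label{thm:main}
Let $n\geq2$. For every measurable set $A\subseteq\R^n$ with $\overline{\delta}(A)>0$ there is a number $\lambda_0$, depending on $A$ and on the parameters in \eqref{eq:aniso}, such that $A$ contains an isometric copy of $\Delta_\lambda$ for each $\lambda\geq\lambda_0$.
\end{theorem}

The choice $a_1=\cdots=a_n=1$ gives Bourgain's theorem in $\R^n$. The dimension is optimal, as $\Delta_\lambda$ does not embed in $\R^{n-1}$. For $n=1$ the statement fails, as $A=\mathbb{Z}+[0,1/10]$ shows.

It is natural to ask whether the powers $\lambda^{a_k}b_k$ can be replaced by arbitrary large numbers. The answer depends on $n$. Write $\ell(\Delta)$ for the length of the shortest edge of a simplex $\Delta$ and $h(\Delta)$ for its smallest altitude. We call $\Delta$ \emph{$\kappa$-thick} if $h(\Delta)\geq\kappa\ell(\Delta)$. This places no restriction on the longest edge. In particular, all simplices
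\begin{equation}\label{eq:indep}
\{\mathbf{0},\lambda_1u_1,\ldots,\lambda_nu_n\},\qquad\lambda_1,\ldots,\lambda_n>0,
\end{equation}
are $\kappa$-thick with one $\kappa=\kappa(u_1,\ldots,u_n)>0$. Indeed, if $\lambda_*=\min_k\lambda_k$, then $\ell\leq\lambda_*$, while the convex hull contains $\lambda_*\{\mathbf{0},u_1,\ldots,u_n\}$, so that $h\gtrsim\lambda_*$.

\begin{theorem}\label{thm:high}
Let $n\geq3$ and $\kappa>0$. For every measurable set $A\subseteq\R^n$ with $\overline{\delta}(A)>0$ there is a number $\lambda_0=\lambda_0(A,\kappa)$ such that $A$ contains an isometric copy of every $\kappa$-thick $n$-dimensional simplex $\Delta$ with $\ell(\Delta)\geq\lambda_0$. In particular, $A$ contains an isometric copy of \eqref{eq:indep} whenever $\min_k\lambda_k$ is sufficiently large.
\end{theorem}

In the plane, which we identify with $\C$, there is exactly one obstruction.

\begin{theorem}\label{thm:plane}
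Let $T_j=\{0,p_j,q_j\}\subseteq\C$ be $\kappa$-thick triangles, with $\kappa>0$ fixed and $|p_j|=\ell(T_j)\to\infty$. The following are equivalent.
\begin{itemize}
\item[(i)] Every measurable set $A\subseteq\C$ with $\overline{\delta}(A)>0$ contains an isometric copy of $T_j$ for all sufficiently large $j$.
\item[(ii)] There is no $z\in\C$ for which the sequence $|q_j-zp_j|$ has a limit point in $(0,\infty)$.
\end{itemize}
\end{theorem}

For example, some planar set of positive upper Banach density contains no right triangle with legs $\lambda$ and $\lambda+1$, for any large $\lambda$. Thus Theorem~\ref{thm:high} is false for $n=2$.

Theorem~\ref{thm:main} follows from the other two. For $n\geq3$ it is a special case of Theorem~\ref{thm:high}. For $n=2$ take any $\lambda_j\to\infty$ and write $\Delta_{\lambda_j}$, up to translation, as in Theorem~\ref{thm:plane}. If $a_1=a_2$, then $(p_j,q_j)$ can be taken to be multiples of a fixed pair, so $|q_j-zp_j|$ vanishes identically or tends to infinity. If $a_1\neq a_2$, then $|q_j/p_j|\to\infty$, and so $|q_j-zp_j|\to\infty$. In both cases (ii) holds.

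\subsection{General scheme of the approach}
We label a simplex $\Delta=\{p_0,\ldots,p_n\}\subseteq\R^n$ so that $p_0=\mathbf{0}$ and $|p_1|=\ell(\Delta)$. Its copies are counted by
\[ \N_\Delta(f_0,\ldots,f_n):=\int_{\R^n}\int_{\mathrm{SO}(n)}\prod_{k=0}^nf_k(x+Up_k)\dd U\dd x, \]
where $\mathrm{d}U$ is the Haar probability measure. As in \cite{B,CMP,K}, we deal separately with a structured part, an error part, and a uniform part. The new difficulty lies in the uniform part. In the plane, high frequencies are not negligible, because the vertices of every copy of $\{0,1,z\}$ obtained by rotation satisfy $x_2-x_0=z(x_1-x_0)$. We therefore measure uniformity by correlation with the plane waves $\chi_\xi(x):=\exp(2\pi ix\cdot\xi)$. For $r>0$ put
\[ \|f\|_{(r)}:=\int_{\R^n}\sup_{\xi\in\R^n}\Big|r^{-n}\int_{y+[0,r]^n}f\,\overline{\chi_\xi}\Big|\dd y. \]

\begin{theorem}\label{thm:uniform}
Let $n\geq2$ and $\kappa,\eta>0$. There is a constant $C=C(n,\kappa,\eta)$ such that
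\[ |\N_\Delta(f_0,\ldots,f_n)|\leq\eta R^n+C\|f_0\|_{(r)} \]
whenever $\Delta$ is $\kappa$-thick, $0<r\leq h(\Delta)$, the functions $f_k$ are measurable with $|f_k|\leq1$, and $f_0$ is supported in a cube of side $R\geq\ell(\Delta)$.
\end{theorem}

Everything reduces to triangles. If three oscillating functions correlate on the vertices of a moving triangle, then the local frequencies of two of them define an infinitesimal motion that preserves many unit distances. We show that such a motion must be infinitesimally rigid. Translations correspond to plane waves. Rotations are incompatible with the third function, unless the triangle is degenerate.

The study of triple products through defect measures and resonances goes back to Joly, M\'etivier, and Rauch \cite{JMR}. Christ \cite{C} developed a quantitative approach that also leads to functional equations for local frequencies. Those works concern three functions of one variable. We also borrow the idea of partitioning according to mass from \cite{CK}, the truncated energy increment from \cite{TTV}, an averaging argument from \cite{V}, and the use of the maximality of $\overline{\delta}(A)$ from \cite{LM1}.

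\subsection{Organization of the paper}
Section~\ref{sec:prelim} collects notation and tools and proves the rigidity lemma. Section~\ref{sec:uniform} proves Theorem~\ref{thm:uniform} and uses it to replace one function by plane waves. Theorems~\ref{thm:high} and~\ref{thm:plane} are proved in Sections~\ref{sec:high} and~\ref{sec:plane}. Section~\ref{sec:closing} comments on what remains open.

\section{Notation and preliminaries}\label{sec:prelim}

\subsection{Basic notation}
Constants in $\lesssim$ and $O(\cdot)$ may depend on $n$ and $\kappa$; further dependence will be clear from the context. We write $\widehat f(\xi)=\int f\overline{\chi_\xi}$. On $\C$ the inner product is $x\cdot y=\re(x\bar y)$. The letter $e=\exp(i\theta)$ denotes a point of the unit circle $\mathbb{S}^1$, and $\sigma$ is the uniform probability measure on that circle. The space $G:=\C\times\mathbb{S}^1$ carries the measure $\mathrm{d}x\dd\sigma(e)$. We use the decay
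\begin{equation}\label{eq:decay}
|\widehat\sigma(\xi)|\lesssim(1+|\xi|)^{-1/2}.
\end{equation}
It also holds for smooth multiples of $\sigma$ and for the uniform measure on the unit sphere of $\R^d$, $d\geq2$; see \cite[Chapter~VIII]{St}.

\begin{lemma}\label{lem:pair}
If $g_{j,\nu}\to g_j$ weakly in $L^2(\C)$ for $j=0,1$, and $\varphi\in C_c(G)$, then
\[ \int_G\varphi(x,e)g_{0,\nu}(x)g_{1,\nu}(x+e)\longrightarrow\int_G\varphi(x,e)g_0(x)g_1(x+e). \]
\end{lemma}

\begin{proof}
By density we may assume that $\varphi=\varphi_1(x)\varphi_2(e)$ is smooth. The map $g\mapsto\varphi_1\int g(\cdot+e)\varphi_2(e)\dd\sigma(e)$ is then compact on $L^2$, since its Fourier multiplier vanishes at infinity.
\end{proof}

Call a map \emph{piecewise $C^1$} on $S\subseteq\R^d$ if almost all of $S$ is covered by countably many Borel sets, on each of which the map agrees with a $C^1$ map defined on $\R^d$. Two $C^1$ maps have the same derivative almost everywhere on the set where they agree. Hence the derivative of a piecewise $C^1$ map is defined a.e.\ on $S$, and identities on $S$ can be differentiated. We need the following fact:
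\begin{itemize}
\item[(M)] \emph{If $S\subseteq\C$ is compact and $w\colon S\to\C$ satisfies $(w(x')-w(x))\cdot(x'-x)\geq0$ for all $x,x'\in S$, then $w$ is piecewise $C^1$ on $S$.}
\end{itemize}
Indeed, $w$ extends to a maximal monotone map. Such a map is differentiable a.e.\ on its domain, by Mignot's theorem \cite[Theorem~3.2]{AA}. A map that is approximately differentiable a.e.\ on a set is piecewise $C^1$ there \cite[3.1.8, 3.1.16]{F}.

\subsection{Semiclassical measures}
Let $N_\nu\to\infty$ and let $(H_\nu)$ be bounded in $L^2_{\mathrm{loc}}(\R^d)$. Along a subsequence there is a nonnegative Radon measure $\mathfrak m$ on $\R^d\times\R^d$ such that
\[ \langle\mathrm{Op}(a)H_\nu,H_\nu\rangle\to\int a\dd\mathfrak m\qquad\text{for all }a\in C_c^\infty(\R^d\times\R^d). \]
Here $\mathrm{Op}(a)=a(x,\nabla/2\pi iN_\nu)$, cut off so that its kernel has compact support. We call $\mathfrak m$ the \emph{semiclassical measure} of $(H_\nu)$ at scale $N_\nu$. Let $(F_\nu)$ be another such sequence, with measure $\mathfrak n$. The following facts are standard; see \cite[Section~1]{GMMP} and \cite[Chapter~5]{Zw}.
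\begin{itemize}
\item[(S1)] If $\nabla H_\nu/N_\nu$ is bounded in $L^2_{\mathrm{loc}}$, then for every $y\in\R^d$ and $\varphi\in C_c^\infty(\R^d)$,
\[ \int\varphi(x)H_\nu(x+y/N_\nu)\overline{H_\nu(x)}\dd x\to\int\varphi(x)\chi_y(\xi)\dd\mathfrak m(x,\xi). \]
These limits determine $\mathfrak m$.
\item[(S2)] If, in addition, $\mathfrak m$ and $\mathfrak n$ are mutually singular, then $H_\nu\overline{F_\nu}\to0$ in the sense of distributions.
\item[(S3)] Let $X_\nu$ be smooth, real, divergence-free vector fields converging in $C^\infty$ to a complete field $X$. If $X_\nu F_\nu=0$, then $\mathfrak n$ is carried by the zero set of $p(x,\xi)=X(x)\cdot\xi$ and is invariant under the Hamiltonian flow of $p$.
\end{itemize}
For (S2), the matrix-valued measure of the pair $(H_\nu,F_\nu)$ is positive semidefinite, so its off-diagonal entries vanish, and the gradient bound prevents $H_\nu$ from escaping to infinite frequency. For (S3), one passes to the limit in $N_\nu^{-1}\langle\mathrm{Op}(a)X_\nu F_\nu,F_\nu\rangle=0$ and $\langle[X_\nu,\mathrm{Op}(a)]F_\nu,F_\nu\rangle=0$. This gives $\int ap\dd\mathfrak n=\int\{p,a\}\dd\mathfrak n=0$.

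\subsection{Infinitesimal rigidity of unit distances}
Let $v_0,v_1\colon\C\to\C$ be bounded Borel maps. Let $E\subseteq G$ consist of all $(x,e)$ with $(v_1(x+e)-v_0(x))\cdot e=0$. On $E$ we define a bounded real function $\omega$ by
\begin{equation}\label{eq:flex}
v_1(x+e)-v_0(x)=i\omega(x,e)e.
\end{equation}
Put $E_x:=\{e:(x,e)\in E\}$ and
\[ S_0:=\{x:\sigma(E_x)>0\},\qquad S_1:=\{y:\sigma(\{e:(y-e,e)\in E\})>0\}. \]
Almost every $(x,e)\in E$ has $x\in S_0$ and $x+e\in S_1$.

\begin{lemma}\label{lem:rigid}
Each $v_j$ is piecewise $C^1$ on $S_j$. For a.e.\ $(x,e)\in E$, both $Dv_0(x)$ and $Dv_1(x+e)$ act as multiplication by $i\omega(x,e)$.
\end{lemma}

\begin{proof}
The substitution $(x,e)\mapsto(x+e,-e)$ interchanges $v_0$ and $v_1$ and preserves $\omega$, so it suffices to prove each claim for $v_0$.

\emph{Step 1: neighbors.} Call $x,x'$ \emph{neighbors} if $x+e=x'+e'$ for some $(x,e),(x',e')\in E$. Put $w:=-iv_0$. For neighbors we have $x'-x=e-e'$ and $w(x')-w(x)=\omega(x,e)e-\omega(x',e')e'$. Therefore
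\begin{equation}\label{eq:strain}
\big|(w(x')-w(x))\cdot(x'-x)\big|=\tfrac12|\omega(x,e)+\omega(x',e')|\,|x'-x|^2\lesssim|x'-x|^2.
\end{equation}
Let $\Gamma_x:=\{tie:t>0,\ e\in E_x\}$. We claim that for a.e.\ $x$ and every $K$,
\begin{equation}\label{eq:cone}
\lim_{\delta\to0}\big|\{p\in\Gamma_x:|p|\leq K,\ x+\delta p\text{ is not a neighbor of }x\}\big|=0.
\end{equation}
Write $e=\exp(i\theta)$ and $e'=\exp(i(\theta-s))$. Apply Lebesgue's density theorem on each circle with a fixed center $x+e$. It shows that, for a.e.\ $(x,e)\in E$, the set of $s$ with $(x+e-e',e')\in E$ has density $1$ at $s=0$. Since
\[ e-e'=2\sin(s/2)\,i\exp(i(\theta-s/2)), \]
\eqref{eq:cone} follows in polar coordinates, by dominated convergence and the continuity of rotations in $L^1(\sigma)$.

\emph{Step 2: differentiability.} By the theorems of Lusin and Egorov, almost all of $S_0$ is covered by countably many compact sets $S\subseteq S_0$ on which $x\mapsto\one_{E_x}\in L^1(\sigma)$ is continuous and \eqref{eq:cone} is uniform in $x$ for each $K$. Almost all of such an $S$ is covered by countably many compact sets $S'\subseteq S$ on which the Lebesgue density of $S$ converges to $1$ uniformly.

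Fix $x_*\in S'$ and put $\Gamma:=\Gamma_{x_*}$. Choose $p$ and $q$ independently and uniformly from $\Gamma\cap B(0,K)$ and $\Gamma\cap B(0,K^2)$, respectively. By the continuity of translations in $L^1$, we can fix $K$ so large that, for every unit vector $u$,
\[ p-u,\ q-u,\ q-p\in\Gamma \]
with probability at least $9/10$. Next fix $c>0$ so small that, for every unit vector $u$,
\begin{equation}\label{eq:dets}
|\det(p,q)|\geq c,\qquad|\det(p-u,q-u)|\geq c
\end{equation}
with probability at least $9/10$.

Take distinct $x,x'\in S'$ near $x_*$. Write $x'=x+\delta u$ with $|u|=1$, and put $y:=x+\delta p$ and $y':=x+\delta q$. As $x,x'\to x_*$, the probability that $y\in S$ tends to $1$. For any point $\tilde x\in S$ approaching $x_*$, the vectors $\tilde p\in\Gamma\cap B(0,2K^2)$ for which $\tilde x+\delta\tilde p$ is not a neighbor of $\tilde x$ form a set of measure $o(1)$. Apply this with $\tilde x=x,x',y$. If $x,x'$ are close enough to $x_*$, we obtain a choice of $p,q$ satisfying \eqref{eq:dets} for which
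\[ (x,y),\quad(x,y'),\quad(y,y'),\quad(x',y),\quad(x',y') \]
are all pairs of neighbors.

The left side of \eqref{eq:strain} does not change if we subtract from $w$ a map $x\mapsto a+ibx$ with $a\in\C$, $b\in\R$. After such a subtraction we may assume that $w(x)=0$ and that $w(y)$ is parallel to $p$. By \eqref{eq:strain} and \eqref{eq:dets}, the first pair gives $w(y)=O(\delta)$. The next two then give $w(y')=O(\delta)$, and the last two give $w(x')=O(\delta)$. Consequently,
\[ \big|(w(x')-w(x))\cdot(x'-x)\big|\leq C|x'-x|^2 \]
for all $x,x'\in S'$ near $x_*$, with $C$ independent of $x,x'$. Applying (M) to $w(x)+Cx$ shows that $v_0$ is piecewise $C^1$ on $S_0$. By symmetry, so is $v_1$ on $S_1$.

\emph{Step 3: the derivative.} The function $\omega=(v_1(x+e)-v_0(x))\cdot ie$ is now piecewise $C^1$ on $E$. Write $D_0:=Dv_0(x)$, $D_1:=Dv_1(x+e)$, and $Y:=(ie)\cdot\nabla_x$. Applying $\partial_\theta$ and $Y$ to \eqref{eq:flex} gives, a.e.\ on $E$,
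\[ D_1(ie)=(\partial_\theta\omega)ie-\omega e,\qquad D_1(ie)-D_0(ie)=(Y\omega)ie. \]
Subtracting and taking components, we get
\begin{equation}\label{eq:jets}
\omega=\widetilde\omega(x,e):=-e\cdot D_0(ie),\qquad\partial_\theta\omega-ie\cdot D_0(ie)=Y\omega.
\end{equation}

The function $\widetilde\omega(x,\cdot)$ is a quadratic form, and we claim that its coefficients are piecewise $C^1$ on $S_0$. For a.e.\ $e$, the function $\widetilde\omega(\cdot,e)$ agrees with $\omega(\cdot,e)$ a.e.\ on $\{x:e\in E_x\}$ and is therefore piecewise $C^1$ there. Choose an infinite sequence of directions independently with law $\sigma$. Almost surely, for a.e.\ $x\in S_0$, the set $E_x$ contains three pairwise non-parallel terms of this sequence. Values in three such directions determine a quadratic form, which proves the claim.

We may thus replace $\omega$ by $\widetilde\omega$ in the second identity of \eqref{eq:jets}, obtaining
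\[ e\cdot D_0e-2\,ie\cdot D_0(ie)=Y\widetilde\omega(x,e). \]
For a.e.\ $x\in S_0$ this identity between trigonometric polynomials holds on a set of positive measure, and hence for all $e$. The left side is even in $e$ and the right side is odd, so both vanish. Thus $e\cdot D_0e=2\,ie\cdot D_0(ie)$ for all $e$. Replacing $e$ by $ie$, we conclude that $e\cdot D_0e=0$ for all $e$. So $D_0$ is multiplication by an imaginary number, and \eqref{eq:jets} identifies this number as $i\omega$.
\end{proof}

\section{The uniform part: proof of Theorem~\ref{thm:uniform}}\label{sec:uniform}

Theorem~\ref{thm:uniform} will be deduced from the following planar statement.

\begin{proposition}\label{prop:planar}
For all $\kappa,\eta>0$ there is $c>0$ with the following property. Suppose that $|z|\geq\kappa$ and $|\im z|\geq\kappa|z|$. Let $f_0,f_1,f_2$ be measurable functions on $\C$ bounded by $1$, with $f_0,f_1$ supported in $B(0,3)$. If $\|\widehat{f_0}\|_\infty\leq c$, then
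\[ \Big|\int_Gf_0(x)f_1(x+e)f_2(x+ze)\Big|\leq\eta. \]
\end{proposition}

Put $\tau:=1/|z|$, $\beta_0:=-iz/|z|$, and $\beta_1:=\beta_0+i\tau$. These parameters lie in the compact set described by
\begin{equation}\label{eq:params}
|\beta_0|=1,\qquad0\leq\tau\leq1/\kappa,\qquad|\re\beta_0|=|\re\beta_1|\geq\kappa.
\end{equation}
The vector field $X:=(\beta_0e)\cdot\nabla_x+\tau\partial_\theta$ on $G$ generates the rotation of the triangle about its vertex $x+ze$. Its flow preserves the measure. In time $t$ it moves the point $x+je$, $j=0,1$, by
\[ \gamma_j(t)e,\qquad\text{where }\gamma_j(t):=\beta_j\int_0^t\exp(i\tau s)\dd s. \]
Call $F\colon G\to\C$ \emph{admissible} if it is measurable, bounded by $1$, and invariant under this flow. One example is $f_2(x+ze)$. Fix $\varphi\in C_c^\infty(\C)$ with $\one_{B(0,3)}\leq\varphi\leq1$. For admissible $F$ define
\[ \mathcal L(g_0,g_1):=\int_G\varphi(x)F(x,e)g_0(x)g_1(x+e). \]

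We measure frequencies in the coordinates $V_0\xi:=\overline{\beta_0}\xi$ and $V_1\xi:=-\overline{\beta_1}\xi$. They are chosen so that
\begin{equation}\label{eq:symbol}
\xi_0\cdot\beta_0e+\xi_1\cdot\beta_1e=(V_0\xi_0-V_1\xi_1)\cdot e.
\end{equation}
The \emph{spectrum} of $g_j$ will mean $V_j(\operatorname{supp}\widehat{g_j})$, and $P_j^\Omega$ will denote the Fourier projection onto $V_j^{-1}\Omega$. By \eqref{eq:symbol}, the function $\chi_{\xi_0}(x)\chi_{\xi_1}(x+e)$ is admissible when $V_0\xi_0=V_1\xi_1$. Hence \emph{both spectra may be translated by a common vector}, at the cost of changing $F$.

\subsection{Separated frequency scales}

\begin{lemma}\label{lem:sep}
Let $N\geq1$ and $K\geq\kappa^{-2}$. If one of $g_0,g_1$ has spectrum in $B(0,N)$ and the other has spectrum outside $B(0,KN)$, then
\[ |\mathcal L(g_0,g_1)|\lesssim K^{-1/8}\|g_0\|_2\|g_1\|_2. \]
\end{lemma}

\begin{proof}
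Compose the integrand with the flow and average over $0\leq t\leq t_0:=N^{-1}K^{-1/2}$. This does not affect $F$. The cutoff $\varphi$ and the low-frequency factor can be frozen at $t=0$, with an error $O(Nt_0\|g_0\|_2\|g_1\|_2)$. Since $\tau t_0\leq1$, we have $|\gamma_j(t)-\gamma_j(t')|\gtrsim|t-t'|$ on $[0,t_0]$. By Plancherel's theorem and \eqref{eq:decay}, the squared $L^2(G)$ norm of the averaged high-frequency factor $g_j$ is
\[ \int|\widehat{g_j}(\xi)|^2\,t_0^{-2}\iint_{[0,t_0]^2}\widehat\sigma\big(|\gamma_j(t)-\gamma_j(t')|\xi\big)\dd t\dd t'\dd\xi\lesssim(KNt_0)^{-1/2}\|g_j\|_2^2. \]
As $KNt_0=K^{1/2}$, the Cauchy--Schwarz inequality completes the proof.
\end{proof}

\subsection{A single frequency scale}
In this subsection and the next, the functions, the admissible weight $F$, and the parameters \eqref{eq:params} all depend on an index $\nu\to\infty$. We suppress this index and pass to subsequences freely.

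\begin{lemma}\label{lem:single}
Let $\mathcal K_0,\mathcal K_1\subseteq\C$ be fixed disjoint compact sets and let $N\to\infty$. If $g_j$ is bounded in $L^2\cap L^4$ and has spectrum in $N\mathcal K_j$ for $j=0,1$, then $\mathcal L(g_0,g_1)\to0$.
\end{lemma}

\begin{proof}
We may assume that the parameters converge, and we use the same letters for their limits. Regard $H(x,\theta):=g_0(x)g_1(x+e)$ and $\overline F$ as functions on $\R^3$. Let $\mathfrak m$ and $\mathfrak n$ be their semiclassical measures at scale $N$, with frequency variables $(\Xi,\Theta)\in\C\times\R$. Bernstein's inequality in $L^4$ shows that $H$ and $\nabla H/N$ are bounded in $L^2_{\mathrm{loc}}$. By (S2) and a smooth partition of unity in $\theta$, it suffices to prove that $\mathfrak m$ and $\mathfrak n$ are mutually singular.

\emph{Step 1: the two measures.} Since $|g_j|^2$ is bounded in $L^2$, the semiclassical measure of $g_j$ has the form $\mathrm{d}\mu_{j,x}(\xi)\dd x$, with finite measures $\mu_{j,x}$ supported in $V_j^{-1}\mathcal K_j$. By (S1),
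\[ g_j(x+y/N)\overline{g_j(x)}\longrightarrow\int\chi_y\dd\mu_{j,x}\qquad\text{weakly in }L^2. \]
Shifting $(x,\theta)$ by $(y,s)/N$ shifts $x+e$ by $(y+ise)/N+O(N^{-2})$. Bernstein's inequality gives $\|g_1(\cdot+y'/N)-g_1(\cdot+y''/N)\|_4\lesssim|y'-y''|$. So, with an arbitrarily small error, we may discard the term $O(N^{-2})$ and treat $y+ise$ as constant on short arcs. Lemma~\ref{lem:pair} now shows that $H(x+y/N,\theta+s/N)\overline{H(x,\theta)}$ converges, in the sense of distributions, to
\[ \iint\chi_y(\xi_0)\chi_{y+ise}(\xi_1)\dd\mu_{0,x}(\xi_0)\dd\mu_{1,x+e}(\xi_1). \]
By (S1), $\mathfrak m$ is the image of $\mathrm{d}\mu_{0,x}(\xi_0)\dd\mu_{1,x+e}(\xi_1)\dd x\dd\theta$ under the map that keeps $(x,\theta)$ and sets
\begin{equation}\label{eq:push}
\Xi=\xi_0+\xi_1,\qquad\Theta=\xi_1\cdot ie.
\end{equation}
By (S3), $\mathfrak n$ is carried by the zero set of $p=\beta_0e\cdot\Xi+\tau\Theta$ and is invariant under the flow
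\begin{equation}\label{eq:ham}
\dot x=\beta_0e,\qquad\dot\theta=\tau,\qquad\dot\Xi=0,\qquad\dot\Theta=-i\beta_0e\cdot\Xi.
\end{equation}

\emph{Step 2: only atoms resonate.} Under \eqref{eq:push} we have $p=(V_0\xi_0-V_1\xi_1)\cdot e$. A finite non-atomic measure in the plane gives positive mass to at most countably many lines. Thus, for fixed $x$ and a.e.\ $e$, the non-atomic part of $\mu_{0,x}$ gives no mass to any of the lines $V_0\xi_0\cdot e=\mathrm{const}$. The same holds for $\mu_{1,y}$, with $y=x+e$ fixed. Hence only pairs of atoms contribute to the restriction of $\mathfrak m$ to $\{p=0\}$.

By the Lusin--Novikov theorem \cite[Theorem~18.10]{Ke}, the atoms lie on the graphs of countably many Borel maps $\xi_j=V_j^{-1}v_j$ with $v_j\colon\C\to\mathcal K_j$. Fix one pair $v_0,v_1$ and define $E$ and $\omega$ as in \eqref{eq:flex}. Note that $\omega\neq0$, because $\mathcal K_0\cap\mathcal K_1=\emptyset$. The projection of $\mathfrak m$ to the variables $(x,\theta)$ is absolutely continuous, so null subsets of $E$ may be discarded. By Lemma~\ref{lem:rigid}, we can split the rest of $E$ into countably many Borel sets $E'$ with the following property: on $E'$, $v_1(x+e)$ agrees with a $C^1$ map whose derivative at $x+e$ is multiplication by $i\omega(x,e)$. We rename that map $v_1$. It remains to show that $\mathfrak n(Z)=0$, where
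\[ Z:=\big\{\big(x,\theta,\xi_0(x)+\xi_1(x+e),\,\xi_1(x+e)\cdot ie\big):(x,e)\in E'\big\}. \]

\emph{Step 3: transversality.} The $C^1$ function $W:=\Theta-\xi_1(x+e)\cdot ie$ vanishes on $Z$. At a point of $Z$, its derivative along \eqref{eq:ham} is
\begin{align*}
\dot W&=-i\beta_0e\cdot(\xi_0+\xi_1)+\tau\,\xi_1\cdot e-D\xi_1(\beta_1e)\cdot ie\\
&=(v_1-v_0)\cdot ie-D\xi_1(\beta_1e)\cdot ie,
\end{align*}
where we used $i\beta_0-\tau=i\beta_1$. The first term equals $\omega$. Since $\xi_1=-v_1/\overline{\beta_1}$, the derivative $D\xi_1$ is multiplication by $-i\omega/\overline{\beta_1}$. Therefore
\begin{equation}\label{eq:transverse}
\dot W=\omega\big(1+\re(\beta_1/\overline{\beta_1})\big)=\frac{2\omega(\re\beta_1)^2}{|\beta_1|^2}\neq0.
\end{equation}
The times at which an orbit of \eqref{eq:ham} visits $Z$ are thus isolated from each other, and so countable. By invariance and Tonelli's theorem, $\mathfrak n(Z)$ is the $\mathfrak n$-integral of the time spent in $Z$ during $[0,1]$. This is zero.
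\end{proof}

\subsection{All frequency scales: proof of Proposition~\ref{prop:planar}}
It suffices to show that $\|\widehat{f_0}\|_\infty\to0$ implies $\mathcal L(f_0,f_1)\to0$. Define measures $\mathbf m_j(\Omega):=\|P_j^\Omega f_j\|_2^2$ and $\mathbf m:=\mathbf m_0+\mathbf m_1$, so that $\mathbf m(\C)\lesssim1$. All squares below have sides parallel to the axes. Let $\rho\to\infty$ so slowly that $\mathbf m_0(Q)\to0$ uniformly over squares $Q$ of side $6\rho$.

Fix a small $s>0$ and put $D_1:=\C$. Given $D_k$, stop if $\mathbf m(D_k)\leq s$. Otherwise, let $\rho_k$ be the smallest number in $\{\rho,2\rho,4\rho,\ldots\}$ for which some square of side $\rho_k$ meets $D_k$ in a set of $\mathbf m$-measure at least $s$. Enlarge this square concentrically, by a factor in $[1,2]$, to a square $Q_k$. By averaging over the factor, we can arrange that
\begin{equation}\label{eq:boundary}
\mathbf m\big(\{v:\dist(v,\partial Q_k\cup\partial(3Q_k))\leq\rho^{1/2}\}\big)\lesssim\rho^{-1/2}.
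\end{equation}
Put
\[ C_k:=D_k\cap Q_k,\qquad C_k^*:=D_k\cap3Q_k,\qquad D_{k+1}:=D_k\setminus Q_k. \]
The process stops after $I\lesssim1/s$ steps. We may assume that $I$, and the set of $k$ with $\rho_k=\rho$, do not depend on $\nu$. If $\rho_k>\rho$, then minimality gives $\mathbf m(C_k^*)\lesssim s$. If $\rho_k=\rho$, then $\mathbf m_0(C_k^*)\to0$.

The product $\C\times\C$ is the disjoint union of the \emph{far} sets
\[ C_k\times(D_k\setminus3Q_k),\qquad(D_k\setminus3Q_k)\times C_k \]
and the \emph{near} sets
\[ C_k\times C_k^*,\qquad(C_k^*\setminus C_k)\times C_k,\qquad D_{I+1}\times D_{I+1}, \]
where $1\leq k\leq I$. Accordingly, $\mathcal L(f_0,f_1)$ is a sum of terms $\mathcal L(P_0^{\Omega_0}f_0,P_1^{\Omega_1}f_1)$. Every set $\Omega_j$ here is a Boolean combination of $2I$ squares. By the M.~Riesz theorem, the projections have $L^4$ operator norms bounded in terms of $I$.

\emph{Far sets.} Translate the spectra so that $Q_k$ is centered at the origin, and let $N\to\infty$ be its side. One spectrum lies in $N[-1/2,1/2]^2$ and the other lies outside $N(-3/2,3/2)^2$. Split the latter into its parts inside and outside $N[-K,K]^2$. The first part contributes $o(1)$ by Lemma~\ref{lem:single}, and the second contributes $O(K^{-1/8})$ by Lemma~\ref{lem:sep}. Since $K$ is arbitrary, every far term tends to $0$.

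\emph{Near sets.} If $\Omega,\Omega'$ are disjoint Boolean combinations of the squares $Q_k,3Q_k$, then
\begin{equation}\label{eq:orth}
P_j^\Omega f_j\,\overline{P_j^{\Omega'}f_j}\longrightarrow0\qquad\text{weakly in }L^2.
\end{equation}
Indeed, the products are bounded in $L^2$. Testing against a Schwartz function with compactly supported Fourier transform only involves frequencies within distance $O(1)$ of the boundaries of the squares, and \eqref{eq:boundary} applies.

Let $H$ be the sum of $P_0^{\Omega_0}f_0(x)P_1^{\Omega_1}f_1(x+e)$ over the near sets, and expand $\int_G\varphi|H|^2$. Two disjoint product sets are disjoint in at least one coordinate. By \eqref{eq:orth} and Lemma~\ref{lem:pair}, all cross terms therefore tend to $0$. The diagonal term of $\Omega_0\times\Omega_1$ tends to
\begin{equation}\label{eq:diag}
\int_G\varphi(x)\psi_0(x)\psi_1(x+e),
\end{equation}
where $\psi_j$ is the weak limit of $|P_j^{\Omega_j}f_j|^2$. Applying \eqref{eq:orth} to $\Omega_j$ and its complement shows that $\psi_j$ is at most the weak limit of $|f_j|^2$. Thus $0\leq\psi_j\leq1$. By construction, either $\psi_0=0$ or $\|\psi_0\|_1,\|\psi_1\|_1\lesssim s$. In the latter case \eqref{eq:decay} bounds \eqref{eq:diag} by
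\[ \int|\widehat{\psi_0}\,\widehat{\psi_1}\,\widehat\sigma|\lesssim K^2\|\psi_0\|_1\|\psi_1\|_1+K^{-1/2}\|\psi_0\|_2\|\psi_1\|_2\lesssim K^2s^2+K^{-1/2}s. \]
This is $O(s^{6/5})$ for $K=s^{-2/5}$. There are $O(1/s)$ near sets, so $\limsup\int_G\varphi|H|^2\lesssim s^{1/5}$.

By the Cauchy--Schwarz inequality, $\limsup|\mathcal L(f_0,f_1)|\lesssim s^{1/10}$ along a subsequence of any given subsequence. As $s$ is arbitrary, the proposition follows.\qed

\subsection{From triangles to simplices}
We now prove Theorem~\ref{thm:uniform}. Rotate $\Delta$ so that $\C=\R^2\times\{\mathbf 0\}$ is orthogonal to the face $\{p_2,\ldots,p_n\}$, and let $\Pi$ be the orthogonal projection onto $\C$. After a dilation and a further rotation we have
\[ \Pi p_0=0,\qquad\Pi p_1=1,\qquad\Pi p_2=\cdots=\Pi p_n=:z. \]
The altitudes of $\Delta$ from $p_0$ and $p_1$ equal the corresponding altitudes of $\{0,1,z\}$. The first is at most $\min\{1,|z|\}$ and the second is $|\im z|/|z|$. Since $\ell(\Delta)\geq1$, both are at least $\kappa$. So $z$ satisfies the hypotheses of Proposition~\ref{prop:planar}, and $r\leq1\leq R$.

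Averaging over rotations and translations of $\C$, we can write $\N_\Delta(f_0,\ldots,f_n)$ as
\[ \int_{\mathrm{SO}(n)}\int_{\R^n}\bigg(\int_G\one_{[0,1]^2}(x)\prod_{k=0}^nf_k\Big(w+U\big(x+(\Pi p_k)e+p_k-\Pi p_k\big)\Big)\bigg)\dd w\dd U. \]
The factors with $k\geq2$ form a single function of $x+ze$. Put $g(x):=\one_{[0,1]^2}(x)f_0(w+Ux)$. By Proposition~\ref{prop:planar}, the inner integral is at most $\eta+c^{-4}\|\widehat g\|_\infty^4$ in absolute value. It vanishes unless $w$ lies in a set of measure $O(R^n)$. Moreover, $\|\widehat g\|_\infty\lesssim\|\widehat g\|_4$, since $g$ is supported in the unit square. Expanding $\|\widehat g\|_4^4$ in physical space gives
\[ \iint\|\widehat g\|_4^4\dd w\dd U=\iiint_{(\R^n)^3}\Psi(y,y')f_0(w)\overline{f_0(w+y)f_0(w+y')}f_0(w+y+y')\dd y\dd y'\dd w. \]
Here $\Psi(y,y')\dd y\dd y'$ is the image, under $(y,y',U)\mapsto(Uy,Uy')$, of a fixed bounded and compactly supported density on $\C^2\times\mathrm{SO}(n)$. This image is indeed absolutely continuous. That is clear for $n=2$. For $n\geq3$, a rotation-invariant measure on pairs of vectors is determined by the law of their Gram matrix, and in our case this law is absolutely continuous.

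Approximate $\Psi$ in $L^1$, to within $\eta c^4$, by a finite sum of products $\Psi_1(y)\Psi_2(y')$ of bounded, compactly supported functions. The error in the triple integral is at most $\eta c^4R^n$. For each product and each $w$, Plancherel's theorem bounds the integral in $y,y'$ by
\[ \|\Psi_1\|_2\|\Psi_2\|_2\,\big\|(f_0\one_{w+Q})^{\wedge}\big\|_\infty, \]
where $Q$ is any cube containing $\operatorname{supp}\Psi_1+\operatorname{supp}\Psi_2$. As $r\leq1$, we can take $Q$ of bounded size with side a multiple of $r$. Subdividing $Q$ into cubes of side $r$ shows that the integral of the last norm over $w$ is at most $|Q|\|f_0\|_{(r)}$. Altogether,
\[ |\N_\Delta(f_0,\ldots,f_n)|\leq O(\eta R^n)+C\|f_0\|_{(r)}, \]
and it remains to rename $\eta$.\qed

\subsection{Approximation by plane waves}
We will use Theorem~\ref{thm:uniform} in the following form. Write $Q_0:=[0,R]^n$.

\begin{proposition}\label{prop:waves}
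Given $n\geq2$ and $\kappa,\eta>0$, there are integers $m$ and $M\geq\max\{m,n,1/\eta\}$ with the following property. Let $f\colon\R^n\to[0,1]$ be measurable and supported in $Q_0$, and let $R=r_0\geq r_1\geq\cdots\geq r_m>0$. Then there are an index $\iota\in\{1,\ldots,m\}$, a finite partition of $Q_0$ into boxes $Q$, frequencies $\xi_{Q,k}$, and coefficients $|c_{Q,k}|\leq M$ such that
\[ \N_\Delta(f(\cdot+y),f,\ldots,f)=\sum_Q\sum_{k=1}^Mc_{Q,k}\,\chi_{\xi_{Q,k}}(y)\,\N_\Delta(\chi_{\xi_{Q,k}},f\one_Q,\ldots,f\one_Q)+O(\eta R^n) \]
for every $\kappa$-thick $\Delta$ with $h(\Delta)\geq r_\iota$ and $\diam\Delta\leq r_{\iota-1}/M^4$, and every $|y|\leq\diam\Delta$.
\end{proposition}

\begin{proof}
Put $c:=\eta/C$, with $C$ from Theorem~\ref{thm:uniform}, and $m:=\lfloor c^{-2}\rfloor+1$. Start with $g_0:=0$. Suppose that $\|f-g_{\iota-1}\|_{(r_\iota)}>cR^n$. By averaging, there are a translated grid of mesh $r_\iota$ and a function $\psi_\iota$, of the form $\cos(2\pi x\cdot\xi+\alpha)$ on each cube of the grid, such that $\int(f-g_{\iota-1})\psi_\iota>cR^n$. Put
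\[ g_\iota:=\one_{Q_0}\min\{1,\max\{0,g_{\iota-1}+c\psi_\iota\}\}. \]
Truncation can only decrease the distance to $f$, so $\|f-g_\iota\|_2^2\leq\|f-g_{\iota-1}\|_2^2-c^2R^n$. Hence for some $\iota\leq m$ the function $g:=g_{\iota-1}$ satisfies $\|f-g\|_{(r_\iota)}\leq cR^n$. By Theorem~\ref{thm:uniform}, replacing $f(\cdot+y)$ with $g(\cdot+y)$ costs $O(\eta R^n)$.

On $Q_0$, the function $g$ is a continuous function of $\psi_1,\ldots,\psi_{\iota-1}$ that depends only on $c$ and $\iota$. Approximate it uniformly, to within $\eta$, by a polynomial. Let the boxes $Q$ be the cells of the common refinement of the grids inside $Q_0$. On each cell the polynomial becomes a sum $\sum_{k\leq M}c_{Q,k}\chi_{\xi_{Q,k}}$ with $|c_{Q,k}|\leq M$, where $M$ depends only on $c$ and $\eta$.

Finally, we move the cutoff $\one_Q$ from the first function to the others. This matters only for those $(x,U)$ for which one of the points $x+y,x+Up_1,\ldots,x+Up_n$ is in $Q_0$, but these points do not all lie in one cell. Such pairs have measure $O(mR^n\diam\Delta/r_{\iota-1})$, and each affects at most two cells. The resulting error is $O(M^2mM^{-4}R^n)=O(\eta R^n)$.
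\end{proof}

\section{Simplices in dimensions $n\geq3$: proof of Theorem~\ref{thm:high}}\label{sec:high}

Put $\delta:=\overline{\delta}(A)$ and suppose that $A$ avoids $\kappa$-thick simplices with arbitrarily large $\ell(\Delta)$. Fix a small $\eta>0$ and take $m,M$ from Proposition~\ref{prop:waves}. Choose $\rho$ so that $A$ has density at most $\delta+\eta$ in every cube $x+[0,\rho]^n$. Successively choose avoided $\kappa$-thick simplices $\Delta_m,\ldots,\Delta_1$, and then $r_0=R$, so that the numbers $r_k:=h(\Delta_k)$ satisfy
\[ r_m\geq M^{12}\rho,\qquad r_{k-1}\geq M^4\diam\Delta_k\quad(1\leq k\leq m). \]
We can also arrange, after translating $A$, that $f:=\one_{A\cap Q_0}$ has integral at least $(\delta-\eta)R^n$. Let $\iota$ be given by Proposition~\ref{prop:waves}. Put $\Delta:=\Delta_\iota$, $h:=h(\Delta)$, and
\[ \tilde f(x):=\rho^{-n}\int_{[0,\rho]^n}f(x+y)\dd y. \]
We will show that
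\begin{align}
&\N_\Delta(\tilde f,f,\ldots,f)\geq(\delta^{n+1}-O(\eta))R^n,\label{eq:hstr}\\
&|\N_\Delta(f,f,\ldots,f)-\N_\Delta(\tilde f,f,\ldots,f)|\lesssim\eta R^n.\label{eq:herr}
\end{align}
For small $\eta$ these contradict $\N_\Delta(f,\ldots,f)=0$. Both estimates use the next lemma, which is where the assumption $n\geq3$ enters.

\begin{lemma}\label{lem:wave}
Let $k,l\in\{1,\ldots,n\}$ be distinct. If $f_1,\ldots,f_n$ are bounded by $1$ and $f_k,f_l\in L^2$, then
\[ |\N_\Delta(\chi_\xi,f_1,\ldots,f_n)|^2\lesssim\|f_l\|_2^2\int|\widehat{f_k}(\zeta)|^2(1+h|\xi|+h|\zeta|)^{-1/2}\dd\zeta. \]
\end{lemma}

\begin{proof}
Move the origin to $p_l$. Let $O_e$, $e\in\mathbb{S}^1$, be the rotations that fix all vertices other than $p_0$ and $p_k$. Replace $U$ by $UO_e$ and average over $e$. The Cauchy--Schwarz inequality and Plancherel's theorem give the claimed bound, with the weight replaced by
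\[ \iiint\chi_\xi(Uy_0)\chi_\zeta(Uy_k)\dd U\dd\sigma(e)\dd\sigma(e'),\qquad y_j:=(O_e-O_{e'})p_j. \]
The distance from $y_0$ to the line $\R y_k$ is $|e-e'|$ times the altitude from $p_0$, so it is at least $h|e-e'|$. Given the direction $u$ of $Uy_k$, the vector $Uy_0$ is uniformly distributed on an $(n-2)$-dimensional sphere of that radius, in a hyperplane orthogonal to $u$. Since $n-2\geq1$, the decay \eqref{eq:decay} bounds the integral in $U$ by a constant times
\[ \int_{\mathbb{S}^{n-1}}\big(h|e-e'|\,|\xi-(\xi\cdot u)u|\big)^{-1/2}\dd u\lesssim(h|e-e'||\xi|)^{-1/2}. \]
By symmetry the same holds with $\zeta$ in place of $\xi$. The integral is also at most $1$, and $|e-e'|^{-1/2}$ is integrable.
\end{proof}

\subsection{The structured part: proof of \eqref{eq:hstr}}
We have $\tilde f\leq\delta+\eta$ and $\int\tilde f\geq(\delta-\eta)R^n$, and $\tilde f$ is supported in $[-\rho,R]^n$. Hence $\|\tilde f-\delta\one_{Q_0}\|_1\lesssim\eta R^n$. Since also $\diam\Delta\leq\eta R$, we may replace $\tilde f$ in any position by the constant $\delta$ at the cost of $O(\eta R^n)$, as long as the last function is $f$. In particular,
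\[ \N_\Delta(\tilde f,f,\ldots,f)=\delta\,\N_\Delta(1,f,\ldots,f)+O(\eta R^n). \]
Next, $|(f-\tilde f)^{\wedge}(\zeta)|\lesssim(\rho|\zeta|)^{1/4}|\widehat f(\zeta)|$. By Lemma~\ref{lem:wave} with $\xi=0$ and $l=n$, we can replace $f$ by $\tilde f$ in any position $1\leq k\leq n-1$ at the cost of $O((\rho/h)^{1/4}R^n)=O(\eta R^n)$. We then replace it by $\delta$. Doing this for each $k$ leaves $\delta^n\int f+O(\eta R^n)$, which proves \eqref{eq:hstr}.

\subsection{The error part: proof of \eqref{eq:herr}}
For $y\in[0,\rho]^n$ we have $|\chi_\xi(y)-1|\lesssim(\rho|\xi|)^{1/4}$. Lemma~\ref{lem:wave} therefore gives
\[ |\chi_\xi(y)-1|\,|\N_\Delta(\chi_\xi,f\one_Q,\ldots,f\one_Q)|\lesssim(\rho/h)^{1/4}|Q|\leq M^{-3}|Q|. \]
Comparing the expansions of Proposition~\ref{prop:waves} at $y$ and at $0$, we obtain
\[ |\N_\Delta(f(\cdot+y),f,\ldots,f)-\N_\Delta(f,\ldots,f)|\lesssim(M^{-1}+\eta)R^n\lesssim\eta R^n. \]
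Averaging over $y$ proves \eqref{eq:herr}, and with it Theorem~\ref{thm:high}.\qed

\section{Triangles in the plane: proof of Theorem~\ref{thm:plane}}\label{sec:plane}

Assume (ii), and suppose that a set $A$ with $\delta:=\overline{\delta}(A)>0$ avoids infinitely many $T_j$. Passing to a subsequence, we may assume that it avoids all of them. By the theorem of Ajtai and Szemer\'edi \cite{AS}, there is an integer $K$ such that every subset of $\{1,\ldots,K\}^2$ with at least $\delta K^2/4$ elements contains a corner $(a,b),(a+d,b),(a,b+d)$ with $d\neq0$. Put $\mathcal T:=\{1/K,2/K,\ldots,1\}$ and write $\N_T(f):=\N_T(f,f,f)$.

Let $f$ be the indicator function of the intersection of $Q_0$ with a translate of $A$. There are arbitrarily large $R$ for which we can achieve $\int f\geq3\delta R^2/4$. For such $f$, and for any triangle $T$ with $\diam T/R$ sufficiently small in terms of $\delta$, we will show that
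\begin{equation}\label{eq:pstr}
\max_{t\in\mathcal T}\N_{tT}(f)\geq\frac{\delta}{8K^3}R^2.
\end{equation}
We will also show that, for every $\eta>0$, one can choose such $R$ and $f$, and an index $j$ with $\diam T_j\leq\eta R$, so that
\begin{equation}\label{eq:perr}
\max_{t\in\mathcal T}|\N_{tT_j}(f)-\N_{T_j}(f)|\lesssim\eta R^2.
\end{equation}
When $\eta$ is small compared with $\delta/K^3$, these estimates contradict $\N_{T_j}(f)=0$. This will prove that (ii) implies (i).

\subsection{The structured part: proof of \eqref{eq:pstr}}
Let $T=\{0,p,q\}$, and choose $x\in Q_0$ and $e\in\mathbb{S}^1$ uniformly at random. The set
\[ \big\{(a,b)\in\{1,\ldots,K\}^2:f\big(x+(ap+bq)e/K\big)=1\big\} \]
has expected density at least $3\delta/4-O(\diam T/R)\geq\delta/2$. With probability at least $\delta/4$, its density is at least $\delta/4$, and then it contains a corner. There are at most $2K^3$ corners. A given one occurs with probability at most $R^{-2}\N_{(|d|/K)T}(f)$, because $-T$ is a rotation of $T$. This gives \eqref{eq:pstr}.

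\subsection{The error part: proof of \eqref{eq:perr}}
Take $m,M$ from Proposition~\ref{prop:waves}. For $g\in L^2(\C)$, Fourier inversion gives
\begin{equation}\label{eq:fourier}
\N_{tT_j}(\chi_\xi,g,g)=\int\widehat g(\zeta)\widehat g(\zeta')\,\widehat\sigma(tZ_j)\dd\zeta,
\end{equation}
where $\zeta':=-\xi-\zeta$ and $Z_j:=\overline{p_j}\zeta+\overline{q_j}\zeta'$. Choose $0<\varepsilon<1$ so that $|\widehat\sigma(tZ)-\widehat\sigma(Z)|\leq M^{-3}$ for all $t\in\mathcal T$, unless $\varepsilon\leq|Z|\leq1/\varepsilon$. Call $j$ \emph{resonant} for $(\zeta,\zeta')$ if $\varepsilon\leq|Z_j|\leq1/\varepsilon$.

We claim that, after passing to a subsequence, \emph{every $(\zeta,\zeta')\in\C^2$ has at most two resonant indices}. We may assume that $q_j/p_j$ tends to some $z\in\C$ or to infinity. Put $(P_j,P_j'):=(p_j,q_j-zp_j)$ in the first case and $(P_j,P_j'):=(q_j,p_j)$ in the second. Then $|P_j|\to\infty$, $P_j'/P_j\to0$, and
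\[ \overline{Z_j}=P_jw+P_j'w', \]
where $w,w'$ depend on $(\zeta,\zeta')$ but not on $j$. By (ii), we may also assume that $|P_j'|$ tends to $0$ or to infinity.

Let $L:=100\varepsilon^{-2}$ and arrange that $|P_{j+1}|\geq L|P_j|$. If $P_j'=0$ for infinitely many $j$, keep only those indices; at most one of them is resonant. Otherwise, arrange that $P_j'\neq0$, that $|P_{j+1}'/P_{j+1}|\leq L^{-1}|P_j'/P_j|$, and that the ratios $|P_{j+1}'/P_j'|$ are either all at least $L$ or all at most $1/L$. If $j<k$ are both resonant, then
\[ \overline{Z_j}-\frac{P_j}{P_k}\overline{Z_k}=P_j'w'\Big(1-\frac{P_k'/P_k}{P_j'/P_j}\Big) \]
implies $\varepsilon/4\leq|P_j'w'|\leq4/\varepsilon$. This can hold for at most one $j$, which proves the claim.

Now successively choose blocks $\mathcal J_m,\ldots,\mathcal J_1$ of $M^3$ indices each, and then a large $r_0=R$. We do this so that the numbers $r_k:=K^{-1}\min_{j\in\mathcal J_k}h(T_j)$ satisfy
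\[ r_{k-1}\geq M^4\max_{j\in\mathcal J_k}\diam T_j\qquad(1\leq k\leq m). \]
Proposition~\ref{prop:waves} provides an index $\iota$ and a single expansion, with $y=0$, that is valid for all $tT_j$ with $j\in\mathcal J_\iota$ and $t\in\mathcal T$. By \eqref{eq:fourier} and the claim,
\[ \frac1{|\mathcal J_\iota|}\sum_{j\in\mathcal J_\iota}\max_{t\in\mathcal T}\big|\N_{tT_j}(\chi_\xi,f\one_Q,f\one_Q)-\N_{T_j}(\chi_\xi,f\one_Q,f\one_Q)\big|\leq5M^{-3}|Q| \]
for every $\xi$ and $Q$. Summing over the terms of the expansion, we see that the average of the left side of \eqref{eq:perr} over $j\in\mathcal J_\iota$ is $O((M^{-1}+\eta)R^2)$. Hence \eqref{eq:perr} holds for some $j\in\mathcal J_\iota$.

\subsection{Necessity of condition (ii)}
This is an elementary lattice construction. Suppose that $|q_j-zp_j|\to d\in(0,\infty)$ along a subsequence. Put $\Lambda:=2d\,\mathbb{Z}[i]$ and
\[ A:=\big\{x\in\C:\dist(wx,\Lambda)<d/10\text{ for each }w\in\{1,z,\bar z\}\big\}. \]
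The map $x\mapsto(x,zx,\bar zx)$ is a homomorphism into the compact group $(\C/\Lambda)^3$. Partition that group into finitely many Borel sets of small diameter. The preimage of one of them has positive upper Banach density, and a translate of this preimage lies in $A$. Thus $\overline{\delta}(A)>0$.

Suppose that an isometry maps $0,p_j,q_j$ to points $x_0,x_1,x_2\in A$. Take $w=z$ if it preserves orientation and $w=\bar z$ otherwise. Then $x_2-x_0-w(x_1-x_0)$ has modulus $|q_j-zp_j|$ and lies within $2d/5$ of $\Lambda$. But every point of modulus $d$ is at distance at least $d$ from $\Lambda$. So $A$ avoids $T_j$ for all large $j$ in the subsequence, and (i) fails.\qed

\section{Closing remarks}\label{sec:closing}

\subsection{Consequences in the plane}
Together with the counterexamples of Bourgain \cite{B} and Graham \cite{G}, Theorem~\ref{thm:main} determines which three-point configurations occur at all large scales in every planar set of positive upper Banach density: exactly the non-collinear ones. It also shows that, in every finite measurable coloring of the plane, a single color class contains isometric copies of all sufficiently large dilates of any given non-degenerate triangle.

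\subsection{Limitations of the approach}
The proof of Proposition~\ref{prop:planar} uses compactness, so it gives no explicit dependence of $C$ on $\eta$ in Theorem~\ref{thm:uniform}.

Non-degeneracy of the triangle enters through the factor $(\re\beta_1)^2$ in \eqref{eq:transverse}. This factor vanishes for collinear points, in agreement with Bourgain's counterexample built from the phase $|x|^2$. Thickness keeps it away from zero. We do not know whether, for $n\geq3$, thickness can be dropped from Theorem~\ref{thm:high} when the assumption on $\ell(\Delta)$ is replaced by $h(\Delta)\geq\lambda_0$.

\end{document}
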